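\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathbb M}
\newcommand{\g}{\mathfrak g}
\newcommand{\cas}{\mathsf c}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}

\title{Spectral gap of Haar unitaries in representations\\ of dimension $\exp(N^{2-\delta})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a fixed number $d\geq 2$ of independent Haar matrices of $SU(N)$ in representations of very large dimension. With probability tending to one, they have a uniform spectral gap simultaneously in all nontrivial irreducible representations of dimension at most $\exp(N^{2-\delta})$, and a gap of order at least $1/\log N$ up to dimension $\exp(O(N^2))$. The best previous range was $\exp(N^{1/3-\delta})$. As applications, two random unitaries form a tensor product expander of every order $t\leq N^{2-\delta}$, and their words of length $O(N^2\log N)$ form a net of $SU(N)$. We also extend strong asymptotic freeness to all dimensions $\exp(o(\sqrt{N\log N}))$. The proofs apply Duhamel's formula and integration by parts to an exponential, and use no moment expansion.
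\end{abstract}

\section{Introduction and main results}

This paper is about independent Haar distributed matrices $U_1,\dots,U_d$ in $SU(N)$, where $d\geq2$ is fixed. To a nontrivial irreducible unitary representation $\pi$ one associates the averaging operator
\begin{equation}\label{defM}
M_\pi=\frac1{2d}\sum_{i=1}^d\big(\pi(U_i)+\pi(U_i)^*\big),
\end{equation}
and one asks whether $\norm{M_\pi}$ stays away from $1$. For fixed $N$ and all $\pi$, this is the spectral gap problem for generic tuples, raised for $SU(2)$ by Gamburd, Jakobson and Sarnak \cite{GJS}. Bourgain and Gamburd \cite{BG} proved a gap for dense subgroups with algebraic entries. Varj\'u \cite{Va} proved, without any arithmetic assumption, a gap which decays polylogarithmically in the highest weight. In both cases the constants depend on $N$.

Another line of work lets $N$ grow and asks for a gap which does not depend on $N$. Hastings \cite{Ha} treated the adjoint representation, and Hastings and Harrow \cite{HH} introduced the problem for higher tensor powers under the name of tensor product expanders. Collins and Male \cite{CM} proved strong asymptotic freeness in the defining representation, and Bordenave and Collins \cite{BC} in tensor representations of small order. Magee and de la Salle \cite{MS}, who view this question as a relaxation of the spectral gap problem, reached all representations of dimension at most $\exp(N^{1/42-\delta})$. Chen, Garza-Vargas and van Handel \cite{CGV} raised the exponent to $1/3-\delta$; see \cite{vH} for a survey. To our knowledge, no uniform gap for a bounded number of Haar matrices was known in all representations of a larger range of dimensions. Our main result gives one for every exponent below $2$.

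\begin{theorem}\label{main}
Consider the following data:
\begin{itemize}
\item an integer $d\geq2$ and a real number $R>0$,
\item independent Haar distributed matrices $U_1,\dots,U_d\in SU(N)$.
\end{itemize}
There is a constant $c=c(d,R)>0$ such that, with probability tending to one as $N\to\infty$, every nontrivial irreducible representation $\pi$ of $SU(N)$ with $\dim\pi\leq\exp(RN^2)$ satisfies
\begin{equation}\label{gap}
\norm{M_\pi}\leq 1-c\,\frac{\log\big(2+N^2/\log\dim\pi\big)}{\log N}.
\end{equation}
In particular, $\norm{M_\pi}\leq 1-c\delta$ whenever $\dim\pi\leq\exp(N^{2-\delta})$.
\end{theorem}

Some comments on this statement are in order.
\begin{itemize}
\item The range contains every representation of dimension $e^{O(N)}$, in particular all exterior powers. It also contains the symmetric powers of order up to $\exp(N^{1-\delta})$.
\item The scale $N^2$ is the dimension of the group. Representations of dimension $e^{O(N^2)}$ suffice to resolve $SU(N)$ at a fixed precision, as the proof of Corollary \ref{app} shows.
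\item The theorem does not solve the spectral gap problem at fixed $N$. We also do not know whether the factor $\log N$ can be removed when $\log\dim\pi$ is of order $N^2$.
\end{itemize}

The motivation comes in part from quantum information theory, where one wants few unitaries whose short products imitate the Haar measure. Write $U_{-i}=U_i^{-1}$, let $e$ range over $\{\pm1,\dots,\pm d\}$, and set $\norm{g}_2^2=N^{-1}\Tr(g^*g)$.

\begin{cor}\label{app}
Fix $\delta,\varepsilon\in(0,1)$. The following hold with probability tending to one.
\begin{enumerate}
\item For every $t\leq N^{2-\delta}$, with $c=c(d)>0$,
$$\Big\Vert\frac1{2d}\sum_e U_e^{\otimes t}\otimes\overline{U_e}^{\otimes t}-\int_{SU(N)}g^{\otimes t}\otimes\overline g^{\otimes t}\,dg\Big\Vert\leq1-c\delta.$$
\item Every $g\in SU(N)$ is within $\norm{\cdot}_2$-distance $\varepsilon$ of a word of length at most $C(d,\varepsilon)N^2\log N$ in the $U_e$.
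\end{enumerate}
\end{cor}

The length in the second assertion is optimal up to the logarithm, because balls of radius $\varepsilon$ have Haar measure at most $e^{-cN^2}$.

In a smaller range we also obtain the optimal value of the gap, and the limit of the norm of every polynomial. Let $u_1,\dots,u_d$ be free Haar unitaries and $u_{-i}=u_i^*$. The \emph{width} of a representation with highest weight $\mu_1\geq\dots\geq\mu_N$ is $w_\pi=\mu_1-\mu_N$.

\begin{theorem}\label{strong}
Let $U_1,\dots,U_d$ be as in Theorem \ref{main}.
\begin{enumerate}
\item Let $\pi$ be nontrivial and irreducible. Let $A_0=A_0^*$ and $A_e=A_{-e}^*$ be matrices of size $D$ with $\norm{A_0}+\sum_e\norm{A_e}\leq1$. Set
$$H=A_0\otimes1+\sum_eA_e\otimes\pi(U_e),\qquad H_{\rm free}=A_0\otimes1+\sum_eA_e\otimes u_e.$$
Then for all $t>0$, with $c=c(d)>0$,
\begin{equation}\label{tail}
\PP\big(\lambda_{\max}(H)\geq\lambda_{\max}(H_{\rm free})+t\big)\leq D\,(\dim\pi)\,e^{-cNt^2/w_\pi}.
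\end{equation}
\item Let $\eta_N\to0$, and let $\mathcal R_N$ be the set of nontrivial irreducible representations with $w_\pi\log\dim\pi\leq\eta_NN$. For every non-commutative $*$-polynomial $Q$, in probability,
$$\sup_{\pi\in\mathcal R_N}\Big|\norm{Q(\pi(U_1),\dots,\pi(U_d))}-\norm{Q(u_1,\dots,u_d)}\Big|\longrightarrow0.$$
The same holds with the supremum over all nontrivial irreducible $\pi$ with $\log\dim\pi\leq\eta_N\sqrt{N\log N}$.
\end{enumerate}
\end{theorem}

Thus the exponent $1/3-\delta$ of \cite{CGV} becomes $1/2$ for strong convergence itself. Representations of small width may be much larger: all exterior powers of order $o(N)$ are covered. We do not prove strong convergence in the whole range of Theorem \ref{main}.

The works \cite{BC,MS,CGV} expand expected traces of words in powers of $1/N$. We use instead an exponential, as do Parraud and Schnelli \cite{PS}. For a polynomial $P$ in Wigner matrices they work with the exponential $e^{\mathrm iyP}$, differentiate it by Duhamel's formula and integrate by parts. The errors are then polynomial in the time $y$, which lets them show that the evolution decorrelates fixed matrices over long times. Both features have analogues here at imaginary time, for $\Phi=e^{\beta H/2}$. First, the derivative of $\Phi$ costs only $\sqrt\beta$, whatever the dimension of $\pi$. Second, in a time of order $\log N$ the evolution spreads the generators of the Lie algebra evenly over its $N^2-1$ directions. The term which obstructs the gap therefore has size about $\sqrt{\beta/N^2}$. Since $\beta$ must be of order $\log\dim\pi$, this explains the threshold. For Theorem \ref{strong} we combine the first feature with the Schur complements that underlie Lehner's formula \cite{Le}.

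Section \ref{frame} collects facts on representations and free unitaries, introduces the derivatives, and derives the consequence of the Schwinger-Dyson equation that we need. Section \ref{energy} proves two estimates on the exponential, one for representations of small width and one for large representations. The main results are deduced in Section \ref{proofs}.

\section{Framework and standard properties}\label{frame}

Unless stated otherwise, $c,C>0$ depend only on $d$ and may change from line to line. In the proof of Theorem \ref{main}, $N$ is large in terms of $d$ and $R$.

\subsection{Definitions from representation theory}

Let $G=SU(N)$, let $\g$ be its Lie algebra and $n=N^2-1$. Fix an orthonormal basis $(T_a)_{a\leq n}$ of $\g$ for the scalar product $\Tr(S^*T)$. For $x,y\in\mathbb R^N$ put
$$(x,y)=\frac1N\sum_{j<k}(x_j-x_k)(y_j-y_k).$$
If $\pi$ is irreducible with highest weight $\mu$, we write $h_\pi=\log\dim\pi$. The Casimir operator $-\sum_ad\pi(T_a)^2$ is the scalar $\cas_\pi$, and
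\begin{equation}\label{weyl}
\cas_\pi=(\mu,\mu)+\sum_{j<k}(\mu_j-\mu_k),\qquad\dim\pi=\prod_{j<k}\Big(1+\frac{\mu_j-\mu_k}{k-j}\Big).
\end{equation}
The next lemma is standard; for its last assertion see also \cite{GLM}.

\begin{lemma}\label{dim}
Every nontrivial irreducible $\pi$ satisfies
$$w_\pi\leq\frac{\cas_\pi}{N-1},\qquad h_\pi\leq\frac{2(1+\log N)}N\,\cas_\pi,\qquad h_\pi\leq N^2+\sum_j|\mu_j|,\qquad\dim\pi\geq\binom{N-1+w_\pi}{w_\pi}.$$
Moreover $\sum_{\pi\neq1}(\dim\pi)^{-2}\to0$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Put $m_l=\mu_l-\mu_{l+1}$, $l'=\min(l,N-l)$ and $v_l=\sum_{j\leq l<k}1/(k-j)$. Then
$$\max\big(l'/2,\log(N/2)\big)\leq v_l\leq l'(1+\log N).$$
By \eqref{weyl}, $\cas_\pi\geq\sum_lm_l\,l(N-l)$ and $h_\pi\leq\sum_lm_lv_l$. This gives the first two bounds. For the third, bound each factor in \eqref{weyl} by $\frac N{k-j}(1+\frac{\mu_j-\mu_k}N)$ and use $\sum_{j<k}\log\frac N{k-j}\leq N^2$.

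The function $h_\pi$ is concave in $(m_l)$, so its minimum on the simplex $\sum_lm_l=w_\pi$ is attained at a vertex. At the $l$-th vertex the dimension is $\prod_{j\leq l<k}(1+\frac{w_\pi}{k-j})$. Each of $1,\dots,N-1$ occurs there as a difference $k-j$, which gives the fourth bound.

Finally, the inequality of arithmetic and geometric means gives $\dim\pi\geq\prod_l(1+m_l)^{v_l}$. Hence $\sum_\pi(\dim\pi)^{-2}\leq\prod_l\zeta(2v_l)$, and this product tends to $1$ because $\sum_l4^{-v_l}\to0$.
\end{proof}

\begin{lemma}\label{split}
For irreducible $\pi,\sigma$ and $X\in\g$,
$$\Omega_{\pi,\sigma}:=-\sum_ad\pi(T_a)\otimes d\sigma(T_a)\leq\frac{w_\pi}N\,\cas_\sigma,\qquad\norm{d\pi(X)}\leq\frac{2\cas_\pi}N\norm X.$$
\end{lemma}

\begin{proof}
Let $\mu,\nu$ be the highest weights. On a component $\tau$ of $\pi\otimes\sigma$, the operator $\Omega_{\pi,\sigma}$ equals $(\cas_\tau-\cas_\pi-\cas_\sigma)/2$. This is largest on the component of highest weight $\mu+\nu$, where it equals
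$$(\mu,\nu)\leq\frac{w_\pi}N\sum_{j<k}(\nu_j-\nu_k)\leq\frac{w_\pi}N\cas_\sigma.$$
If $x_1\geq\dots\geq x_N$ are the eigenvalues of $-\mathrm iX$, the largest eigenvalue of $-\mathrm i\,d\pi(X)$ is $(\mu,x)\leq2\norm X\cas_\pi/N$. The same applies to $-X$.
\end{proof}

\subsection{Definitions from free probability}

We realize $u_e$ as left multiplication by the generator $g_e$ on $\ell^2(\mathbb F_d)$, with $g_{-e}=g_e^{-1}$. These operators generate $C_r^*(\mathbb F_d)$. We use three published facts.
\begin{itemize}
\item Kesten \cite{Ke}: $\norm{\frac1{2d}\sum_eu_e}=\sqrt{2d-1}/d$, which is less than $0.87$ for $d\geq2$.
\item Pisier \cite{Pi}: a unital completely contractive map from ${\rm span}(1,u_1,\dots,u_d)$ to a $C^*$-algebra which sends each $u_i$ to a unitary extends to a $*$-homomorphism of $C_r^*(\mathbb F_d)$.
\item Powers \cite{Po}: $C_r^*(\mathbb F_d)$ is simple for $d\geq2$.
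\end{itemize}
The following lemma is the usual recursion for the Green function of a tree; compare \cite{Le}.

\begin{lemma}\label{green}
Suppose that $\lambda_{\max}(H_{\rm free})<0$. There are positive definite $G_e,S\in\M_D(\C)$ such that, with $B_e=A_e^*G_eA_e$,
$$S=-A_0-\sum_eB_e,\qquad G_e^{-1}=S+B_{-e}.$$
In particular $S$, $B_e$ and $G_e^{-1}$ have norm at most $\norm{A_0}$.
\end{lemma}

\begin{proof}
Compress the positive invertible operator $-H_{\rm free}$ to the reduced words whose rightmost letter is $g_e$. Let $G_e$ be the diagonal block at $g_e$ of the inverse of this compression. Removing the vertex $g_e$ splits these words into right translates of the analogous sets for the letters $f\neq-e$. Schur's formula therefore gives $G_e^{-1}=-A_0-\sum_{f\neq-e}B_f$. The Schur complement of $-H_{\rm free}$ at the identity is $S$.
\end{proof}

\subsection{Derivatives on the group}

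Fix a nontrivial irreducible representation $\pi$ on a space $V$, an integer $D$ and a sign $z\in\{1,-1\}$. We work in the Hilbert space
$$L^2\big(G^d;\M_D(\C)\otimes\End V\big),\qquad\langle\Phi,\Psi\rangle=\E\Tr(\Phi^*\Psi),$$
on which matrices act by left multiplication. Put
$$\rho_e=z\,\pi(U_e),\qquad\gamma(T)=\cas_\pi^{-1/2}d\pi(T),\qquad\gamma_a=\gamma(T_a).$$
Thus $\gamma_a^*=-\gamma_a$ and $\sum_a\gamma_a^*\gamma_a=1$.

Let $L_e(T)$ be $\cas_\pi^{-1/2}$ times the derivative at $s=0$ along $U_e\mapsto e^{sT}U_e$, and write $L_{e,a}=L_e(T_a)$. Since $U_{-e}=U_e^{-1}$,
\begin{equation}\label{der}
L_{e,a}(\rho_e)=\gamma_a\rho_e,\qquad L_{e,a}(\rho_{-e})=-\rho_{-e}\gamma_a,\qquad L_e(T)=-L_{-e}\big(\Ad(U_{-e})T\big).
\end{equation}
We set $\norm{\nabla\Phi}^2=\sum_{i=1}^d\sum_a\norm{L_{i,a}\Phi}^2$. By \eqref{der}, it dominates $\sum_a\norm{L_{e,a}\Phi}^2$ for every letter $e$. All the functions that we differentiate are Lipschitz, and on such functions the operators
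$$P_e=\sum_a\gamma_a^*L_{e,a},\qquad\T\Phi=\sum_a\gamma_a^*\Phi\gamma_a$$
are symmetric. We call $\Phi$ \emph{equivariant} if $\Phi(gUg^{-1})=\pi(g)\Phi(U)\pi(g)^{-1}$ for all $g\in G$.

\begin{lemma}\label{pingpong}
For every letter $e$,
\begin{equation}\label{edge}
P_e\rho_e+\rho_eP_{-e}=\rho_e.
\end{equation}
If $\Phi$ is equivariant, then
\begin{equation}\label{vertex}
\sum_eP_e\Phi=\Phi-\T\Phi.
\end{equation}
Moreover, for every Lipschitz $\Psi$,
\begin{equation}\label{pos}
\langle\Psi,P_e\Psi\rangle\geq-\frac{w_\pi}N\norm{\nabla\Psi}^2,\qquad\text{and}\qquad\T\geq-\frac{w_\pi}N.
\end{equation}
\end{lemma}

\begin{proof}
The elements $T_a'=\Ad(U_{-e})T_a$ form an orthonormal basis, and $\gamma_a^*\rho_e=\rho_e\gamma(T_a')^*$. By \eqref{der},
$$P_e\rho_e\Psi=\rho_e\Psi-\rho_e\sum_a\gamma(T_a')^*L_{-e}(T_a')\Psi=\rho_e(1-P_{-e})\Psi.$$
Differentiating the equivariance relation gives $\sum_eL_{e,a}\Phi=\gamma_a\Phi-\Phi\gamma_a$, whence \eqref{vertex}.

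The operators $-\cas_\pi^{1/2}L_{e,a}$ generate the left regular representation in the variable $U_e$. On its isotypic component of type $\sigma$ we have $P_e=-\Omega_{\pi,\sigma}/\cas_\pi$ and $\sum_aL_{e,a}^*L_{e,a}=\cas_\sigma/\cas_\pi$. Likewise $\T=-\Omega_{\pi,\pi^*}/\cas_\pi$ on $\End V=V\otimes V^*$. So \eqref{pos} follows from Lemma \ref{split}.
\end{proof}

The model for these relations is the projection of $\ell^2(\mathbb F_d)$ onto the words beginning with $g_e$. These projections are positive, satisfy \eqref{edge} and have sum at most one.

\subsection{The Schwinger-Dyson equation and the derivative of an exponential}

The next estimate does not depend on the dimension. The bilinear form in its proof is the Duhamel two-point function of statistical mechanics \cite{DLS}.

\begin{prop}\label{dirichlet}
Let $H=A_0+\sum_eA_e\rho_e$ be self-adjoint and $b=\sum_e\norm{A_e}$. Let $\varphi$ be a real Lipschitz function on $G^d$ with $\sum_{i>0,a}|L_{i,a}\varphi|^2\leq v^2$ almost everywhere. For $\beta>0$, the function $\Phi=e^{\beta(H-\varphi)/2}$ satisfies
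$$\norm{\nabla\Phi}^2\leq(b\beta+v^2\beta^2)\norm\Phi^2.$$
\end{prop}

\begin{proof}
Put $J=H-\varphi$. On families $X=(X_{i,a})$ of self-adjoint matrix functions, consider the positive symmetric form
$$\mathcal B(X,Y)=\sum_{i>0,a}\E\int_0^1\Tr\big(X_{i,a}e^{t\beta J}Y_{i,a}e^{(1-t)\beta J}\big)\,dt.$$
By Duhamel's formula, in an eigenbasis of $J$ with eigenvalues $\lambda_p$,
$$(L_{i,a}\Phi)_{pq}=\frac\beta2\,(L_{i,a}J)_{pq}\int_0^1e^{\beta(t\lambda_p+(1-t)\lambda_q)/2}\,dt.$$
Jensen's inequality gives $\norm{\nabla\Phi}^2\leq\frac{\beta^2}4\mathcal B(\nabla J,\nabla J)$.

Invariance of the Haar measure gives the Schwinger-Dyson equation
$$\E\big[L_{i,a}\Tr\big((L_{i,a}H)e^{\beta J}\big)\big]=0.$$
By \eqref{der}, $\sum_{i>0,a}L_{i,a}^2H=-(H-A_0)$. Summing the equations over $i$ and $a$, we get
$$\beta\,\mathcal B(\nabla H,\nabla J)=\E\Tr\big((H-A_0)e^{\beta J}\big)\leq b\norm\Phi^2.$$
Also $\mathcal B(\nabla\varphi,\nabla\varphi)\leq v^2\norm\Phi^2$. Hence, by the Cauchy-Schwarz inequality,
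$$\mathcal B(\nabla J,\nabla J)\leq\frac b\beta\norm\Phi^2+\frac12\mathcal B(\nabla J,\nabla J)+\frac{v^2}2\norm\Phi^2,$$
and the claim follows.
\end{proof}

\section{Estimates on the exponential}\label{energy}

\subsection{Representations of small width}

When $w_\pi$ is small, \eqref{pos} says that the $P_e$ are almost positive. This suffices to compare $H$ with its free model.

\begin{prop}\label{narrow}
Let $H$ be as in Theorem \ref{strong} and $\lambda=\lambda_{\max}(H_{\rm free})$. For all $\beta>0$,
$$\frac d{d\beta}\log\E\Tr e^{\beta H}\leq\lambda+C\,\frac{w_\pi}N(1+\beta).$$
\end{prop}

\begin{proof}
Take $z=1$. Fix $\eta\in(0,1)$ and replace $A_0$ by $A_0-\lambda-\eta$, which has norm at most $3$. Denote the shifted operator by $H'$. Lemma \ref{green} applies to it, and we define
$$Y_e=G_e^{-1/2}-G_e^{1/2}A_e\rho_e.$$
The coefficients commute with $P_e$, so that
$$Y_e^*P_eY_e=G_e^{-1}P_e-A_eP_e\rho_e-A_{-e}\rho_{-e}P_e+B_e\rho_e^*P_e\rho_e.$$
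We sum over $e$ and use \eqref{edge}. The two middle terms give $-\sum_eA_e\rho_e$. The two others give
$$\sum_e\big((S+B_{-e})P_e+B_e(1-P_{-e})\big)=S\sum_eP_e+\sum_eB_e.$$
By the formula for $S$, we obtain the identity
\begin{equation}\label{sos}
-H'=S\Big(1-\sum_eP_e\Big)+\sum_eY_e^*P_eY_e.
\end{equation}

Evaluate \eqref{sos} on the equivariant function $\Phi=e^{\beta H/2}$. By \eqref{vertex}, the first term gives $\langle\Phi,S\T\Phi\rangle$. Since $S\geq0$ commutes with $\T$, this is at least $-3\frac{w_\pi}N\norm\Phi^2$ by \eqref{pos}. Next, $\norm{G_e^{-1/2}}^2\leq3$ and $\norm{G_e^{1/2}A_e}^2\leq3$, so
$$\norm{\nabla(Y_e\Phi)}^2\leq C\big(\norm{\nabla\Phi}^2+\norm\Phi^2\big)\leq C(1+\beta)\norm\Phi^2,$$
where we used Proposition \ref{dirichlet} with $\varphi=0$. Applying \eqref{pos} to each $Y_e\Phi$, we conclude that
$$\langle\Phi,H\Phi\rangle\leq\Big(\lambda+\eta+C\frac{w_\pi}N(1+\beta)\Big)\norm\Phi^2.$$
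The logarithmic derivative in the statement is $\langle\Phi,H\Phi\rangle/\norm\Phi^2$. It remains to let $\eta\to0$.
\end{proof}

\subsection{Decorrelation of the generators}

For large representations the $P_e$ are far from positive, and we bound $P_e\Phi$ directly. The only input is an approximate equidistribution in $\g\otimes\g$. The invariant vectors of $\Ad\otimes\Ad$ form a line. We denote by $\Pi$ the orthogonal projection onto it, whose entries are $\Pi_{(a,a'),(b,b')}=\delta_{aa'}\delta_{bb'}/n$.

\begin{lemma}\label{decor}
Let $g$ be a random element of $G$ with $\norm{\E[\Ad g\otimes\Ad g]-\Pi}\leq\theta\leq1$. Let $\xi,\zeta_1,\dots,\zeta_n$ be deterministic vectors in the tensor product of $V$ with a Hilbert space. Then
\begin{align}
\E\Big\Vert\sum_a\gamma_a^*\pi(g)\zeta_a\Big\Vert^2&\leq\Big(\frac1n+n^2\theta\Big)\sum_a\norm{\zeta_a}^2,\label{far}\\
\E\Big\Vert\sum_a\gamma_a^*\pi(g)\gamma_a\xi\Big\Vert^2&\leq C\Big(\theta^{1/4}+\sqrt{N/\cas_\pi}+\frac1N\Big)\norm\xi^2.\label{near}
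\end{align}
\end{lemma}

It is essential that no dimensional factor multiplies $\theta^{1/4}$ in \eqref{near}.

\begin{proof}
Let $O$ be the orthogonal matrix of $\Ad g$ in the basis $(T_a)$. Then $\gamma_a^*\pi(g)=\pi(g)\sum_bO_{ab}\gamma_b^*$, so the left side of \eqref{far} equals
$$\sum_{a,a',b,b'}\E[O_{ab}O_{a'b'}]\,\langle\gamma_b\zeta_a,\gamma_{b'}\zeta_{a'}\rangle.$$
The contribution of $\Pi$ is $\frac1n\sum_a\norm{\zeta_a}^2$. The rest is at most $\theta\big(\sum_{a,b}\norm{\gamma_b\zeta_a}\big)^2\leq n^2\theta\sum_a\norm{\zeta_a}^2$.

For \eqref{near}, assume $\norm\xi=1$ and put
$$\gamma_a^g=\gamma(\Ad(g)T_a),\qquad\kappa=\sum_a\gamma_a^*\gamma_a^g.$$
Then $\norm\kappa\leq1$, and the left side of \eqref{near} is $\E\langle\xi,\kappa^*\kappa\xi\rangle$.

We first replace $\kappa^*$ by $\kappa$. The formula $\sum_aT_aXT_a=X/N-\Tr(X)$ gives
$$\kappa-\kappa^*=\sum_a[\gamma_a^g,\gamma_a]=\cas_\pi^{-1}\,d\pi\big(\Tr(g)g^{-1}-\Tr(g^{-1})g\big).$$
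By Lemma \ref{split}, $\norm{\kappa-\kappa^*}\leq4|\Tr g|/N$. Moreover $|\Tr g|^2=1+\Tr O$ and
$$\E(\Tr O)^2=\Tr\E[O\otimes O]\leq1+n^2\theta.$$
Hence $\E\norm{\kappa-\kappa^*}\leq C(\theta^{1/4}+1/N)$.

Next we write
\begin{equation}\label{square}
\kappa^2=\sum_{a,b}\gamma_a\gamma_b\gamma_a^g\gamma_b^g+\sum_{a,b}\gamma_a[\gamma_a^g,\gamma_b]\gamma_b^g.
\end{equation}
The row $(\gamma_a)_a$ and the column $(\gamma_b^g)_b$ have norm one. The block matrix $([\gamma_a^g,\gamma_b])_{a,b}$ is the product of $O^T$ and $([\gamma_a,\gamma_b])_{a,b}$. Up to a sign, the latter equals $\cas_\pi^{-1/2}\sum_c\gamma_c\otimes{\rm ad}(T_c)$. The Casimir of the adjoint representation is $2N$. By the operator Cauchy-Schwarz inequality, the second sum in \eqref{square} therefore has norm at most $\sqrt{2N/\cas_\pi}$.

The first sum in \eqref{square} contributes
$$\sum_{a,b,a',b'}\E[O_{a'a}O_{b'b}]\,\langle\gamma_b\gamma_a\xi,\gamma_{a'}\gamma_{b'}\xi\rangle.$$
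The families $(\gamma_b\gamma_a\xi)_{a,b}$ and $(\gamma_{a'}\gamma_{b'}\xi)_{a',b'}$ have $\ell^2$-norm one. The contribution of $\Pi$ is $1/n$, and the rest has modulus at most $\theta$. This proves \eqref{near}.
\end{proof}

\subsection{Large representations}

We now take $D=1$ and put $M=\frac1{2d}\sum_e\rho_e=zM_\pi$. Define
\begin{equation}\label{penalty}
\vartheta(U)=\Big\Vert\frac1{2d}\sum_e\Ad U_e\otimes\Ad U_e-\Pi\Big\Vert\in[0,1],\qquad\varphi=\max(\vartheta-0.9,0).
\end{equation}
The function $\varphi$ penalizes the tuples which mix badly in $\g\otimes\g$. It is invariant under simultaneous conjugation, and $|\varphi(U)-\varphi(U')|\leq4\max_i\norm{U_i-U_i'}$. So Proposition \ref{dirichlet} applies with $v^2=16/\cas_\pi$. Set
$$\K=1-M+\varphi\geq0,\qquad\Phi_\beta=e^{-\beta\K/2},\qquad Z(\beta)=\norm{\Phi_\beta}^2=\E\Tr e^{-\beta\K}.$$
The function $Z$ is log-convex. Hence the mean energy
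$$\mathcal E(\beta)=-\frac{Z'(\beta)}{Z(\beta)}=\frac{\langle\Phi_\beta,\K\Phi_\beta\rangle}{\norm{\Phi_\beta}^2}$$
is nonnegative and nonincreasing.

\begin{prop}\label{large}
There is $c_0=c_0(d)>0$ with the following property. Assume that $\cas_\pi\geq N^{4/3}$, and let $\beta,\epsilon>0$ satisfy
$$\beta\leq\cas_\pi,\qquad\epsilon\leq c_0,\qquad\epsilon\beta N^{120\epsilon}\leq c_0N^2.$$
Then $\mathcal E(\beta)>\epsilon$.
\end{prop}

We argue by contradiction, in three steps. The first expands $P_e\Phi$ by Duhamel's formula, the second bounds it with Lemma \ref{decor}, and the third shows that such a bound is incompatible with a small energy.

\begin{proof}
Take $c_0\leq10^{-3}$ and suppose that $\mathcal E(\beta)\leq\epsilon$. Put $s=60\log N$ and $\Phi=\Phi_{\beta+2s}$. Since $\mathcal E\leq\epsilon$ on $[\beta,\infty)$,
\begin{equation}\label{growth}
\norm{\Phi_{\beta+2s-2t}}\leq e^{\epsilon t}\norm\Phi\qquad(0\leq t\leq s).
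\end{equation}

\textbf{Step 1 (Using Duhamel's formula):} We have $\Phi=e^{-s\K}\Phi_\beta$ and $L_{e,a}M=\frac1{2d}(\gamma_a\rho_e-\rho_{-e}\gamma_a)$. Therefore
\begin{equation}\label{duhamel}
P_e\Phi=\sum_a\gamma_a^*e^{-s\K}L_{e,a}\Phi_\beta+\int_0^s\sum_a\gamma_a^*e^{-t\K}\Big(\frac{\gamma_a\rho_e-\rho_{-e}\gamma_a}{2d}-(L_{e,a}\varphi)\Big)\Phi_{\beta+2s-2t}\,dt.
\end{equation}
Fix $U$. Let $g_t\in G$ be the product of $k_t$ independent uniform elements of the list $(U_e)$, where $k_t$ is Poisson with mean $t$. Writing $\mathbf E$ for the expectation over this walk, we have
\begin{equation}\label{walk}
e^{-t\K}=e^{-t\varphi}\,\mathbf E\big[z^{k_t}\pi(g_t)\big],\qquad\norm{\mathbf E[\Ad g_t\otimes\Ad g_t]-\Pi}\leq\theta_t:=e^{-t(1-\vartheta)}.
\end{equation}
The second bound also holds for $g_tU_{-e}$ in place of $g_t$. By \eqref{penalty}, for every $U$,
\begin{equation}\label{decay}
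e^{-t\varphi}\theta_t^{1/2}\leq e^{-t/20},\qquad e^{-t\varphi}\theta_t^{1/8}\leq e^{-t/80}.
\end{equation}

\textbf{Step 2 (Bounding the terms of the expansion):} We apply \eqref{walk}, Jensen's inequality and Lemma \ref{decor} for each fixed $U$, and then integrate over $U$.

By \eqref{far} and \eqref{decay}, the first term of \eqref{duhamel} has norm at most
$$\big(n^{-1/2}+ne^{-s/20}\big)\norm{\nabla\Phi_\beta}\leq\frac CN\norm{\nabla\Phi_\beta}.$$
Since $\beta\leq\cas_\pi$, Proposition \ref{dirichlet} and \eqref{growth} give $\norm{\nabla\Phi_\beta}\leq\sqrt{17\beta}\,N^{60\epsilon}\norm\Phi$.

In the integral, write $\Psi=\Phi_{\beta+2s-2t}$. For the term $\gamma_a\rho_e$ we use \eqref{near} with $g=g_t$ and $\xi=\rho_e\Psi$. For the term $\rho_{-e}\gamma_a$ we use it with $g=g_tU_{-e}$ and $\xi=\Psi$. As $\cas_\pi\geq N^{4/3}$, \eqref{decay} shows that both have norm at most
$$C\big(e^{-t/80}+N^{-1/12}\big)\norm\Psi.$$
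The term with $L_{e,a}\varphi$ has norm at most $4\cas_\pi^{-1/2}\norm\Psi$, and so obeys the same bound. Because $\epsilon\leq10^{-3}$,
$$\int_0^s\big(e^{-t/80}+N^{-1/12}\big)e^{\epsilon t}\,dt\leq C+60N^{0.06-1/12}\log N\leq C.$$
Together with \eqref{growth}, this proves that
\begin{equation}\label{Pbound}
\norm{P_e\Phi}\leq C\Big(1+N^{60\epsilon}\frac{\sqrt\beta}N\Big)\norm\Phi.
\end{equation}
By \eqref{edge}, the same bound holds for $\norm{P_e\rho_e\Phi}$.

\textbf{Step 3 (Counting the letters):} The function $\Phi$ is equivariant and takes positive values. Thus $\langle\Phi,\T\Phi\rangle=\sum_a\E\Tr(\Phi\gamma_a^*\Phi\gamma_a)\geq0$, and \eqref{vertex} gives
$$\sum_e\langle\Phi,P_e\Phi\rangle\leq\norm\Phi^2.$$
On the other hand, \eqref{edge} gives, for each of the $2d$ letters,
$$\langle\rho_e\Phi,P_e\rho_e\Phi\rangle+\langle\Phi,P_{-e}\Phi\rangle=\norm\Phi^2.$$
Summing these identities and using the symmetry of $P_e$, we get
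\begin{align*}
(2d-2)\norm\Phi^2&\leq\sum_e\big(\langle\rho_e\Phi,P_e\rho_e\Phi\rangle-\langle\Phi,P_e\Phi\rangle\big)\\
&\leq\sum_e\norm{(\rho_e-1)\Phi}\big(\norm{P_e\rho_e\Phi}+\norm{P_e\Phi}\big).
\end{align*}
Since $\varphi\geq0$,
$$\sum_e\norm{(\rho_e-1)\Phi}^2=4d\,\langle\Phi,(1-M)\Phi\rangle\leq4d\,\epsilon\norm\Phi^2.$$
With \eqref{Pbound} and the assumptions on $\beta$ and $\epsilon$, we arrive at
$$2d-2\leq C\sqrt\epsilon\Big(1+N^{60\epsilon}\frac{\sqrt\beta}N\Big)\leq2C\sqrt{c_0}.$$
As $d\geq2$, this is false when $c_0$ is small enough.
\end{proof}

\section{Proof of the main theorems}\label{proofs}

\begin{proof}[Proof of Theorem \ref{strong}]
Integrating Proposition \ref{narrow} and using Markov's inequality, we bound the left side of \eqref{tail} by
$$D(\dim\pi)\exp\Big(-\beta t+C\frac{w_\pi}N(\beta+\beta^2)\Big).$$
If $t\geq2Cw_\pi/N$, the choice $\beta=Nt/(4Cw_\pi)$ gives \eqref{tail}. If $t>2$, the event is empty. In the remaining case $Nt^2/w_\pi\leq4C$, and the right side of \eqref{tail} exceeds $1$ for $c$ small, because $\dim\pi\geq2$.

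For the second assertion, fix the coefficients and $t>0$. By \eqref{tail}, the probability that the deviation occurs for some $\pi\in\mathcal R_N$ is at most
$$D\sum_{\pi\neq1}(\dim\pi)^{1-ct^2/\eta_N},$$
which tends to zero by Lemma \ref{dim}. The norm of an arbitrary pencil $B_0\otimes1+\sum_iB_i\otimes\pi(U_i)$ is the largest eigenvalue of its self-adjoint dilation. Consequently every subsequence has a further subsequence along which, almost surely,
$$\limsup_N\sup_{\pi\in\mathcal R_N}\Big\Vert B_0\otimes1+\sum_iB_i\otimes\pi(U_i)\Big\Vert\leq\Big\Vert B_0\otimes1+\sum_iB_i\otimes u_i\Big\Vert$$
for all coefficients with rational entries, and hence for all coefficients.

Fix such a realization, any choice of $\pi_N\in\mathcal R_N$, and a free ultrafilter on this subsequence. The map $1\mapsto1$, $u_i\mapsto(\pi_N(U_i))_N$ into the norm ultraproduct is completely contractive. By Pisier's theorem it extends to a $*$-homomorphism of $C_r^*(\mathbb F_d)$, and by Powers' theorem this homomorphism is isometric. Since $\pi_N$ and the ultrafilter are arbitrary, the supremum in the statement tends to zero along the subsequence. This proves the convergence in probability.

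Finally, suppose that $h_\pi\leq\eta_N\sqrt{N\log N}$. For large $N$, the lower bound on $\dim\pi$ in Lemma \ref{dim} forces $w_\pi\leq N^{2/3}$. The same bound then gives $\dim\pi\geq(N/w_\pi)^{w_\pi}\geq N^{w_\pi/3}$. Hence $w_\pi h_\pi\leq3h_\pi^2/\log N\leq3\eta_N^2N$, and the previous case applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $\cas_\pi\leq N^{4/3}$. By Lemma \ref{dim}, $w_\pi\leq2N^{1/3}$ and $h_\pi\leq CN^{1/3}\log N$. We apply \eqref{tail} to $\pm M_\pi$ and use Kesten's formula. For large $N$,
$$\PP(\norm{M_\pi}>0.9)\leq2(\dim\pi)\,e^{-cN^{2/3}}\leq(\dim\pi)^{-2}.$$
By Lemma \ref{dim}, with probability tending to one all these representations satisfy $\norm{M_\pi}\leq0.9$, and hence \eqref{gap}. The nontrivial components of $\Ad\otimes\Ad$ have Casimir at most $4N+4$, so they are among them. On this event we therefore have $\varphi(U)=0$.

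Now let $\cas_\pi\geq N^{4/3}$ and $h=h_\pi\leq RN^2$, and fix the sign $z$. We claim that there is $\beta>0$ with
\begin{equation}\label{goal}
\int_0^\beta\mathcal E\geq4h,\qquad\frac h\beta\geq c(d,R)\,\frac{\log(2+N^2/h)}{\log N}.
\end{equation}
We may assume $c_0\leq1$. Put $c_1=\min(c_0/2,1/240)$ and $x=N^2/h$, so that $x\leq N^2$.

If $x\geq(4/c_0)^2$, take
$$\epsilon=c_1\frac{\log x}{\log N},\qquad\beta=\frac{4h}\epsilon.$$
Then $\epsilon\leq c_0$ and $\epsilon\beta N^{120\epsilon}\leq4hx^{1/2}\leq c_0N^2$. By Lemma \ref{dim}, $\beta\leq Ch\log N\leq\cas_\pi$ for large $N$. Proposition \ref{large} gives $\mathcal E(\beta)>\epsilon$. Since $\mathcal E$ is nonincreasing, \eqref{goal} follows.

If $x<(4/c_0)^2$, take
$$\beta_0=N^2\log N,\qquad\beta=e^{4R/c_1}\beta_0.$$
In this case Lemma \ref{dim} gives $\cas_\pi\geq cN^3/\log N$, which exceeds $\beta$ for large $N$. For $\beta'\in[\beta_0,\beta]$, the number $\epsilon=c_1N^2/\beta'$ satisfies $N^{120\epsilon}\leq2$, so Proposition \ref{large} gives $\mathcal E(\beta')>c_1N^2/\beta'$. Thus $\int_0^\beta\mathcal E\geq4RN^2\geq4h$. Also $h/\beta\geq c(d,R)/\log N$, and \eqref{goal} holds again.

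Since $Z(0)=e^h$, \eqref{goal} yields $Z(\beta)\leq e^{-3h}$. If $\varphi(U)=0$ and $\lambda_{\max}(zM_\pi)\geq1-h/\beta$, then $\Tr e^{-\beta\K}\geq e^{-h}$. By Markov's inequality,
$$\PP\Big(\varphi(U)=0,\ \lambda_{\max}(zM_\pi)\geq1-\frac h\beta\Big)\leq e^{-2h}=(\dim\pi)^{-2}.$$
By Lemma \ref{dim}, the sum of these probabilities over both signs and all $\pi$ tends to zero. This proves \eqref{gap}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{app}]
The norm in the first assertion is the maximum of $\norm{M_\pi}$ over the nontrivial components of $g^{\otimes t}\otimes\overline g^{\otimes t}$. For large $N$ these satisfy $h_\pi\leq2t\log N\leq N^{2-\delta/2}$, and Theorem \ref{main} applies.

For the second assertion, consider
$$f(g)=\Big(1-\tfrac14\norm{g-1}_2^2\Big)^k=\Big(\frac12+\frac{\Tr g+\Tr\overline g}{4N}\Big)^k.$$
Expanding the power shows that $f=\sum_\pi p_\pi\Tr\pi(\cdot)/\dim\pi$, where $(p_\pi)$ is a probability vector and $p_1=\int f$. Only highest weights with $\sum_j|\mu_j|\leq k$ occur, and for them $h_\pi\leq N^2+k$ by Lemma \ref{dim}.

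By the volumetric bound on covering numbers, a ball of radius $\varepsilon/2$ has Haar measure at least $(c\varepsilon)^{2N^2}$. Choosing $k=\lceil C(\varepsilon)N^2\rceil$, we thus have
$$p_1\geq(c\varepsilon)^{2N^2}(1-\varepsilon^2/16)^k\geq4(1-\varepsilon^2/4)^k.$$
By Theorem \ref{main}, with probability tending to one, all the nontrivial $\pi$ that occur satisfy $\norm{M_\pi}\leq1-c(d,\varepsilon)/\log N$. Let $\omega$ be a uniformly random word of length $\ell$ in the $U_e$. For every $g\in G$,
$$\mathbf E f(g^{-1}\omega)\geq p_1-\Big(1-\frac{c(d,\varepsilon)}{\log N}\Big)^\ell.$$
For $\ell=\lceil C(d,\varepsilon)N^2\log N\rceil$ the right side is at least $2(1-\varepsilon^2/4)^k$. Hence some word $\omega$ of length $\ell$ satisfies $\norm{\omega-g}_2<\varepsilon$.
\end{proof}

\end{document}
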